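\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\title{On the constant in Yau's lower bound for nodal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Logunov proved that the zero set of a Laplace eigenfunction with eigenvalue $\lambda$ has measure at least $c\sqrt\lambda$, for an unspecified constant $c>0$. We obtain an explicit universal constant in every dimension. On any closed smooth $n$-manifold $M$ the measure is at least $\Vol(M)\sqrt\lambda/(2\pi\sqrt n)$ for all large $\lambda$, which is within a factor $2\sqrt n$ of the best possible bound. On compact normal homogeneous spaces the inequality holds for every $\lambda$. In Gauss space the nodal set of any nonconstant eigenfunction has more than half the surface area of a hyperplane through the origin.
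\end{abstract}

\section{Introduction and main results}

Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, let $u\not\equiv0$ be a real solution of $\Delta u+\lambda u=0$ with $\lambda>0$, and write $Z_u=\{u=0\}$. Yau \cite{Y} conjectured that $\HH^{n-1}(Z_u)$ is comparable to $\sqrt\lambda$. The lower bound was proved for surfaces by Br\"uning \cite{B} and by Yau, and for analytic metrics by Donnelly and Fefferman \cite{DF}. For smooth metrics, after partial results in \cite{SZ} and \cite{CM}, it was established by Logunov \cite{L}. The local estimate behind his proof was sharpened by Logunov, Priya and Sartori \cite{LPS}, and Wang \cite{W} recently gave it the optimal dependence on the doubling index for Euclidean harmonic functions.

These results determine the exponent in the lower bound. They leave open how much nodal set there must be per unit volume and unit frequency. For surfaces there is a numerical answer \cite{S}.

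\begin{theorem*}[Savo]
Let $M$ be a closed surface. If its curvature is nonnegative, or if $\lambda$ is large enough, then
$$\HH^1(Z_u)>\tfrac1{11}\operatorname{Area}(M)\sqrt\lambda .$$
\end{theorem*}

To our knowledge no numerical counterpart has been available for $n\ge3$, even on flat tori or round spheres, and there has been no estimate of the dependence of the constant on $n$. The geometric arguments used for surfaces do not extend, because in higher dimensions a set of tiny area can have large capacity. The constants in \cite{DF}, \cite{L}, \cite{LPS} and \cite{W} are not specified. In this paper we give an explicit constant in all dimensions, and it decays only like $n^{-1/2}$.

Throughout, solutions are real valued, $B(x,r)$ is an open ball and $|E|$ is Lebesgue measure.

\begin{defn}
Let $m_n$ be the mean of $|x_1|$ over the unit sphere of $\R^n$. We set
$$
\theta_n=1-\sqrt{1-\frac1n},\qquad
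\kappa_n=\frac{\theta_n}{\pi m_n}=\frac{\Gamma(\frac{n+1}2)}{\sqrt\pi\,\Gamma(\frac n2)}\,\theta_n .
$$
\end{defn}

Thus $\kappa_2=0.146\ldots$, $\kappa_3=0.116\ldots$ and $\kappa_4=0.100\ldots$. Since $m_n\le n^{-1/2}$ and $\theta_n>1/(2n)$,
$$\kappa_n>\frac1{2\pi\sqrt n}.$$

\begin{example}\label{plane}
The function $\cos kx_1$ on $M=(\R/2\pi\mathbb Z)^n$ has nodal measure $\frac1\pi\Vol(M)\sqrt\lambda$. So no universal constant can exceed $1/\pi$.
\end{example}

\begin{example}\label{growing}
The function $e^{bx_1}\cos(\sqrt{1+b^2}\,x_2)$ solves $\Delta u+u=0$ in $\R^n$, and its zero set has density $\sqrt{1+b^2}/\pi$. Thus the equation alone bounds neither the rate of growth nor the rate of oscillation of a solution.
\end{example}

The first theorem is Euclidean and has no growth hypothesis.

\begin{theorem}\label{thm1}
For $n\ge2$ and $\varepsilon>0$ there is $R_0$ such that, if $R\ge R_0$ and $u\not\equiv0$ solves $\Delta u+u=0$ in $B(0,R)\subset\R^n$, then
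$$\HH^{n-1}(Z_u\cap B(0,R))\ge(\kappa_n-\varepsilon)\,|B(0,R)| .$$
\end{theorem}

It leads to our main result.

\begin{theorem}\label{thm2}
Let $M$ be a connected smooth Riemannian manifold of dimension $n\ge2$. Let $u_j\not\equiv0$ solve $\Delta u_j+\lambda_ju_j=0$ in $M$, with $\lambda_j\to\infty$. Then for every open set $\Omega\subset M$,
$$\liminf_{j\to\infty}\frac{\HH^{n-1}(Z_{u_j}\cap\Omega)}{\sqrt{\lambda_j}}\ge\kappa_n\Vol(\Omega).$$
\end{theorem}

Here $M$ need not be complete, so eigenfunctions with arbitrary boundary conditions are included. For $n=2$ and large $\lambda$ the theorem also improves the constant $1/11$.

On spaces with enough symmetry the estimate holds for each individual eigenfunction. A \emph{compact normal homogeneous space} is a quotient $G/H$ of a compact connected Lie group by a closed subgroup, with the metric induced by a bi-invariant metric on $G$. Flat tori and symmetric spaces of compact type are examples.

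\begin{theorem}\label{thm3}
Let $n\ge2$ and let $u$ be nonconstant.
\begin{enumerate}[a)]
\item If $\Delta u+\lambda u=0$ on an $n$-dimensional compact normal homogeneous space $M$, then
$$\HH^{n-1}(Z_u)\ge\kappa_n\Vol(M)\sqrt\lambda .$$
\item If $u$ is a spherical harmonic of degree $\ell$ on $S^n$, then
$$\frac{\HH^{n-1}(Z_u)}{\HH^{n-1}(S^{n-1})}\ge\ell-\sqrt{\frac{n-1}n\,\ell(\ell-1)}>\frac{\ell+n-1}{2n}.$$
\item If $u$ is a polynomial on $\R^n$ with $\Delta u-x\cdot\nabla u=-\ell u$, then
$$(2\pi)^{-\frac{n-1}2}\int_{Z_u}e^{-|x|^2/2}\,d\HH^{n-1}\ge\ell-\sqrt{\ell(\ell-1)}>\frac12 .$$
\end{enumerate}
\end{theorem}

The first inequalities in b) and c) are equalities for $\ell=1$. (On $S^2$ and for large $\ell$, the two-dimensional estimate of Gichev \cite{G} is stronger than b).) We do not determine the optimal constant in Theorem \ref{thm2}. By Example \ref{plane} it lies in $[\kappa_n,1/\pi]$. The ratio of these bounds is less than $2.8$ for $n=3$ and less than $2\sqrt n$ in general.

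The proofs rest on the following observation. On a random line the restriction $f$ of $u$ satisfies $f''/f=-\lambda/n$ on average. For an analytic function of controlled growth, a negative average of $f''/f$ forces a definite number of \emph{real} zeros. The necessary control of growth is obtained by rescaling an extremal sequence of solutions.

The use of complexified lines in nodal geometry goes back to \cite{DF}. Reflecting the zeros of an analytic function into a half-plane is a classical device (see \cite{Le}), and Wang \cite[Section 2]{W} combines it with a compactness argument to relate growth to the logarithmic derivative. Our new ingredient is the second order inequality of Proposition \ref{key}. We also use one theorem from \cite{W} and one from \cite{L}, stated as Lemmas \ref{wang} and \ref{logunov}. They serve only to provide compactness, so their constants do not enter $\kappa_n$.

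Section \ref{sec:2} contains elementary estimates in the disc, and section \ref{sec:3} the inequality for real zeros. The rescaling is carried out in section \ref{sec:4}. The three theorems are proved in sections \ref{sec:5}, \ref{sec:6} and \ref{sec:7}.

\section{Basic facts about reflected zeros}\label{sec:2}

Let $\D$ be the unit disc, $\D^+$ its upper half, $I=[-\frac12,\frac12]$ and $U=\{z\in\D^+:|z|<\frac34\}$. We write $z=x+iy$ and
$$\beta_a(z)=\frac{z-a}{1-\bar az},\qquad \frac{\beta_a'}{\beta_a}(z)=\frac{1-|a|^2}{(z-a)(1-\bar az)}\qquad(a\in\D).$$
For $x\in I$, $x\neq a$, we have $\im(\beta_a'/\beta_a)(x)=\frac12\operatorname{sign}(\im a)P_a(x)$, where
\begin{equation}\label{Pa}
P_a(x)=\frac{2|\im a|}{|x-a|^2}\cdot\frac{(1-|a|^2)(1-x^2)}{|1-ax|^2}\ge0 .
\end{equation}

\begin{defn}\label{reflect}
Let $\varphi\not\equiv0$ be holomorphic near $\overline\D$. Write $\varphi=e^g\prod_a\beta_a$ in $\D$, where $a$ runs over the zeros in $\D$ with multiplicity. Let $a^\flat$ be the one of $a,\bar a$ that lies in the closed lower half-plane. We put
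$$
\varphi^\flat=e^g\prod_a\beta_{a^\flat},\qquad F=\frac{(\varphi^\flat)'}{\varphi^\flat},\qquad
P_\pm=\sum_{\pm\im a>0}P_a ,
$$
$$
S=\max_{\overline\D}|\varphi|,\qquad K(\varphi)=1+\log\frac{S}{\max_I|\varphi|}.
$$
\end{defn}

The function $\varphi^\flat$ is holomorphic near $\overline\D$, has no zeros in $\D^+$, and satisfies $|\varphi^\flat|=|\varphi|$ on $\partial\D^+$.

\begin{lemma}\label{bounds}
With $K=K(\varphi)$ and an absolute constant $C$:
\begin{enumerate}[a)]
\item $\max_I|g'|\le CK$ and $\int_IP_\pm\le CK$;
\item $|F|\le CK/y$ and $|F'|\le CK/y^2$ in $U$;
\item $\log(S/|\varphi^\flat(i/2)|)\le CK$ and $\|\log(S/|\varphi|)\|_{L^2(I)}\le CK$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the maximum principle $\log S-\re g\ge0$. If $|\varphi|$ attains its maximum over $I$ at $x_0$, then
$$\big(\log S-\re g(x_0)\big)+\sum_a\log\frac1{|\beta_a(x_0)|}=K-1,$$
and all the terms are nonnegative. For $|z|\le\frac12$ the quantity $1-|\beta_a(z)|^2$ is comparable to $1-|a|$. Hence $\sum(1-|a|)\le CK$. By Harnack's inequality, $\log S-\re g$, $|g'|$ and $|g''|$ are at most $CK$ for $|z|\le\frac34$.

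Now a) follows from (\ref{Pa}), and b) from the formula for $\beta_a'/\beta_a$ and the bound $|z-a^\flat|\ge y$. For c), note that $|\beta_{a^\flat}(i/2)|\ge\frac13$, so $\log(1/|\beta_{a^\flat}(i/2)|)\le C(1-|a|)$. Also $\|\log|\beta_a|\|_{L^2(I)}\le C(1-|a|)$: the bound holds pointwise if $|a|\ge\frac34$, and otherwise follows from the local square integrability of the logarithm. It remains to sum over $a$.
\end{proof}

We recall a standard fact on boundary values (see \cite[Section 3.1]{H}). Let $H$ be holomorphic in $U$ with $|H|\le A/y^2$, and let $\omega\in C_c^\infty(-\frac12,\frac12)$. Put $\tilde\omega=(\omega+iy\omega'-\frac12y^2\omega'')\eta(y)$, where $\eta\in C_c^\infty(-\frac12,\frac12)$ equals $1$ near $0$. Then $\bar\partial\tilde\omega=O(y^2)$, and Stokes' theorem gives
\begin{equation}\label{pairing}
\langle H,\omega\rangle:=\lim_{y\downarrow0}\int H(x+iy)\,\omega(x)\,dx=2i\iint_UH\,\bar\partial\tilde\omega\,dx\,dy .
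\end{equation}
So $|\langle H,\omega\rangle|\le C_\omega A$. By dominated convergence, $\langle H_j,\omega\rangle\to\langle H,\omega\rangle$ whenever $H_j\to H$ pointwise in $U$ with a common bound $A$.

\section{An inequality for real zeros}\label{sec:3}

Fix $\chi\in C_c^\infty(-\frac12,\frac12)$ with $\chi\ge0$ and $\int\chi=1$. Let $\mathcal A$ be the class of functions $f\not\equiv0$ that are holomorphic near $\overline\D$ and real on $[-1,1]$. For $f\in\mathcal A$ and $\varepsilon>0$ define
$$
J_\varepsilon(f)=\re\int\chi\,\frac{f''}{f+i\varepsilon}\,dx,\qquad
J(f)=\liminf_{\varepsilon\downarrow0}J_\varepsilon(f),\qquad
\nu(f)=\sum_{a\in I,\ f(a)=0}\chi(a),
$$
zeros being counted with multiplicity. The numbers $J(f)$, $\nu(f)$ and $K(f)$ do not change when $f$ is multiplied by a positive constant. The zeros of $f$ are symmetric about $\R$. Hence, in Definition \ref{reflect} applied to $f$, the function $g'$ is real on $I$ and $P_+=P_-=:P$. It follows that
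\begin{equation}\label{imF}
\im\langle F,\omega\rangle=-\int\omega P\,dx-\pi\sum_{a\in I,\ f(a)=0}\omega(a)
\end{equation}
for real $\omega\in C_c^\infty(-\frac12,\frac12)$.

\begin{lemma}\label{identity}
If $f\in\mathcal A$, then
\begin{align}
J_\varepsilon(f)&\ge-C\,K(f)^2\qquad\text{for all }\varepsilon>0,\label{crude}\\
J(f)&\ge\re\langle F'+F^2,\chi\rangle+\int\chi P^2\,dx,\label{fine}
\end{align}
where $C$ depends only on $\chi$.
\end{lemma}

\begin{proof}
Apply Definition \ref{reflect} to $\varphi=f+i\varepsilon$, which has no zeros on $[-1,1]$, and call the resulting functions $g_\varepsilon$, $F_\varepsilon$, $P_\pm$. Let $G=\varphi'/\varphi$. On $I$,
$$G=F_\varepsilon+iP_+,\qquad \im F_\varepsilon=\im g_\varepsilon'-\tfrac12(P_++P_-).$$
Therefore $\re G'=\re F_\varepsilon'$ and
$$\re G^2=\re F_\varepsilon^2-2P_+\im F_\varepsilon-P_+^2=\re F_\varepsilon^2+P_+P_--2P_+\im g_\varepsilon' .$$
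Since $f''/\varphi=G'+G^2$, we obtain
\begin{equation}\label{exact}
J_\varepsilon(f)=\re\langle F_\varepsilon'+F_\varepsilon^2,\chi\rangle+\int\chi P_+P_--2\int\chi P_+\im g_\varepsilon' .
\end{equation}
On $I$ we have $|\varphi|\ge\max(|f|,\varepsilon)$, so $K(\varphi)\le K(f)+\log2$. As $P_+P_-\ge0$, Lemma \ref{bounds} and (\ref{pairing}) give (\ref{crude}).

Let $\varepsilon\to0$. The zeros of $\varphi$ converge to those of $f$. A zero that tends to $\partial\D$ contributes a term $\beta_a'/\beta_a$ that tends to $0$ locally uniformly in $\D$, and so does its reflection. Hence $g_\varepsilon'\to g'$ off the zeros of $f$, and then locally uniformly in $\D$ by the maximum principle. Also $F_\varepsilon\to F$ in $U$.

Consequently the first term on the right of (\ref{exact}) tends to $\re\langle F'+F^2,\chi\rangle$. The last term tends to $0$, because $\im g'=0$ on $I$ and $\int_IP_+$ is bounded. In the middle term keep only the zeros that tend to nonreal zeros of $f$ in $\D$. This can only decrease $P_+$ and $P_-$, and both reduced sums tend to $P$ uniformly on $I$. This proves (\ref{fine}).
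\end{proof}

\begin{prop}\label{key}
Let $f_j\in\mathcal A$, $N_j\to\infty$, $b\in\R$ and $\tau>0$. Suppose that, for some $\eta_j\to0$,
\begin{align}
N_j^{-1}\log|f_j(x+iy)|&\le bx+\tau|y|+\eta_j\quad\text{in }\overline\D,\label{upper}\\
N_j^{-1}\log|f_j(x)|&\to bx\quad\text{in }L^1(-1,1).\label{mean}
\end{align}
Then for every $s\in[0,\tau]$,
$$\liminf_{j\to\infty}\Big(\frac{J(f_j)}{N_j^2}+2\pi(\tau-s)\frac{\nu(f_j)}{N_j}\Big)\ge b^2-s^2 .$$
\end{prop}

\begin{proof}
It suffices to prove the inequality along a subsequence of any given subsequence. The hypotheses imply $K(f_j)=O(N_j)$. Let $F_j$ and $P_j$ be the functions $F$ and $P$ associated to $f_j$.

We first find the limit of $F_j/N_j$. The function
$$W_j=bx+\tau y+\eta_j-N_j^{-1}\log|f_j^\flat|$$
is harmonic in $\D^+$, with at most finitely many logarithmic singularities on the boundary. So it is the integral of its boundary values against harmonic measure. These values are nonnegative by (\ref{upper}), and $W_j(i/2)$ is bounded by Lemma \ref{bounds} c).

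By (\ref{mean}), the part of the integral coming from the diameter tends to $0$ locally uniformly in $\D^+$. The part coming from the semicircle is nonnegative, vanishes on $(-1,1)$ and is bounded at $i/2$. The odd extensions of such functions form a normal family in $\D$, as the Poisson formula shows. Thus, along a subsequence, $W_j\to W$ locally uniformly in $\D^+$, where $W$ is harmonic in $\D$, odd in $y$ and nonnegative in $\D^+$. The smooth function $T(x)=\tau-\partial_yW(x,0)$ therefore satisfies
$$T\le\tau\quad\text{on }(-1,1).$$
Applying $\partial_x-i\partial_y$ to $W_j$, we see that $F_j/N_j$ converges in $\D^+$ to a function that is holomorphic in $\D$ and equals $b-iT$ on the diameter. By Lemma \ref{bounds} b) and (\ref{pairing}),
\begin{align}
N_j^{-1}\im\langle F_j,\omega\rangle&\to-\int\omega T\qquad(\omega\text{ real}),\label{lim1}\\
N_j^{-2}\re\langle F_j'+F_j^2,\chi\rangle&\to b^2-\int\chi T^2 .\label{lim2}
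\end{align}

Put $\psi=T-s$, so that $\psi\le\tau-s$ and $2\psi T-\psi^2=T^2-s^2$. Using $t^2\ge2\psi t-\psi^2$, and then (\ref{imF}) and (\ref{lim1}) with $\omega=\chi\psi$, we get
\begin{align*}
\frac1{N_j^2}\int\chi P_j^2&\ge\frac2{N_j}\int\chi\psi P_j-\int\chi\psi^2\\
&=\int\chi(2\psi T-\psi^2)-\frac{2\pi}{N_j}\sum_{a\in I,\ f_j(a)=0}\chi(a)\psi(a)+o(1)\\
&\ge\int\chi T^2-s^2-2\pi(\tau-s)\frac{\nu(f_j)}{N_j}+o(1).
\end{align*}
Add (\ref{lim2}) and apply (\ref{fine}). The integrals of $\chi T^2$ cancel, and the proposition follows.
\end{proof}

Equality holds for $f_j(z)=\cos(\tau N_jz)$, $b=0$ and $s=\tau$.

\section{Rescaling an extremal sequence}\label{sec:4}

Define
$$\alpha(R)=\inf_u\frac{\HH^{n-1}(Z_u\cap B(0,R))}{|B(0,R)|},\qquad \alpha_*=\liminf_{R\to\infty}\alpha(R),$$
where $u$ runs over the nonzero solutions of $\Delta u+u=0$ in $B(0,R)$. Example \ref{plane} shows that $\alpha_*\le1/\pi$, and Theorem \ref{thm1} says that $\alpha_*\ge\kappa_n$. We show here that the density $\alpha_*$ is approached by solutions that grow like those of Example \ref{growing}. We need the following scaled form of \cite[Theorem 1.4]{W}.

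\begin{lemma}[Wang]\label{wang}
If $d\ge3$ and $h\not\equiv0$ is harmonic in $B(x,4r)\subset\R^d$, then
$$\log\frac{\sup_{B(x,r)}|h|}{\sup_{B(x,r/2)}|h|}\le C_d\Big(1+r^{1-d}\,\HH^{d-1}\big(Z_h\cap B(x,2r)\big)\Big).$$
\end{lemma}

\begin{prop}\label{rescale}
There are $b\in\R^n$, numbers $N_k\to\infty$ and solutions $v_k$ of $\Delta v_k+N_k^2v_k=0$, defined in balls that exhaust $\R^n$, such that for every ball $B$,
\begin{align}
\lim_{k\to\infty}N_k^{-1}\log\sup_B|v_k|&=\sup_{x\in B}\,b\cdot x,\label{sup}\\
\limsup_{k\to\infty}N_k^{-1}\HH^{n-1}(Z_{v_k}\cap B)&\le\alpha_*|B|.\label{dens}
\end{align}
\end{prop}

\begin{proof}
By the definition of $\alpha_*$ and a dilation, there are $R_j\to\infty$ and nonzero solutions of $\Delta u_j+R_j^2u_j=0$ in $B(0,1)$ such that the measures $\mu_j=R_j^{-1}\HH^{n-1}|_{Z_{u_j}}$ have total mass tending to $\alpha_*|B(0,1)|$.

If $B\subset B(0,1)$ is a ball of radius $r$, then $\mu_j(B)\ge\alpha(rR_j)|B|$. Any open set $V\subset B(0,1)$ can be filled, up to arbitrarily small measure, by finitely many disjoint balls. Hence $\liminf\mu_j(V)\ge\alpha_*|V|$. Taking complements,
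\begin{equation}\label{equi}
\limsup_{j\to\infty}\mu_j(B)\le\alpha_*|B|\qquad\text{for every ball }B\subset B(0,1).
\end{equation}

Let $L_j(x,r)=R_j^{-1}\log\sup_{B(x,r)}|u_j|$. Apply Lemma \ref{wang}, with $d=n+1$, to the harmonic function $u_j(x)e^{R_jt}$. If $B(x,4r)\subset B(0,1)$, it gives
$$L_j(x,r)-L_j(x,r/2)\le r/2+CR_j^{-1}+Cr^{1-n}\mu_j(B(x,2r)).$$
By (\ref{equi}), with $C=C(n)$,
\begin{equation}\label{doubling}
\limsup_{j\to\infty}\big(L_j(x,r)-L_j(x,r/2)\big)\le Cr .
\end{equation}

Put $r_0=1/20$ and normalize $u_j$ so that $L_j(0,r_0)=0$. If $B(x,r)\subset B(0,r_0)$, then $L_j(x,r)\le0$. Doubling the radius until it lies in $[2r_0,4r_0)$ produces a ball that contains $B(0,r_0)$, so (\ref{doubling}) also bounds $L_j(x,r)$ from below. After passing to a subsequence, $L_j(x,r)$ has a finite limit $L(x,r)$ for all such balls with rational centre and radius. For rational $x$ let $p(x)=\inf_rL(x,r)$. Summing (\ref{doubling}) over dyadic radii,
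$$p(x)\le L(x,r)\le p(x)+Cr .$$
If $x'\in B(x,r)$ is rational, then $p(x')\le L(x,r)\le p(x)+Cr$. So $p$ extends to a Lipschitz function on $B(0,r_0/3)$. Comparison with small rational balls now shows that
\begin{equation}\label{supp}
R_j^{-1}\log\sup_B|u_j|\to\sup_Bp
\end{equation}
for every ball $B$ with closure in $B(0,r_0/3)$.

By Rademacher's theorem $p$ is differentiable at some point $x_0$. Let $b=\nabla p(x_0)$ and
$$v_k(x)=e^{-R_jp(x_0)}\,u_j(x_0+x/k),\qquad N_k=R_j/k,\qquad j=j(k).$$
Fix a ball $B$ and a large $k$, and let $j\to\infty$. By (\ref{supp}), $N_k^{-1}\log\sup_B|v_k|$ tends to $\sup_{x\in B}k\big(p(x_0+x/k)-p(x_0)\big)$. By (\ref{equi}), the upper limit of $N_k^{-1}\HH^{n-1}(Z_{v_k}\cap B)$ is at most $\alpha_*|B|$. A diagonal choice of $j(k)$ with $N_k\ge k$ therefore gives (\ref{sup}) and (\ref{dens}) for all rational balls, and hence for all balls.
\end{proof}

\begin{prop}\label{complex}
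Let $v_k$ be as above and $\tau=\sqrt{1+|b|^2}$. Then $v_k$ extends holomorphically to any given ball of $\C^n$ once $k$ is large, and
\begin{align}
N_k^{-1}\log|v_k(x+iy)|&\le b\cdot x+\tau|y|+o(1)\quad\text{locally uniformly in }\C^n,\label{cupper}\\
N_k^{-1}\log|v_k(x)|&\to b\cdot x\quad\text{in }L^2_{\rm loc}(\R^n).\label{L2}
\end{align}
\end{prop}

\begin{proof}
Let $h$ be harmonic near $\overline{B(0,r)}\subset\R^d$. With $\sigma$ the normalized surface measure, Poisson's formula reads
$$h(z)=\int_{|\zeta|=r}\frac{r^{d-2}(r^2-z\cdot z)}{\big((\zeta-z)\cdot(\zeta-z)\big)^{d/2}}\,h(\zeta)\,d\sigma(\zeta).$$
For $z=x+iy$ the real part of $(\zeta-z)\cdot(\zeta-z)$ is $|\zeta-x|^2-|y|^2$. So the formula extends $h$ holomorphically to $|x|+|y|<r$, and
\begin{equation}\label{poisson}
|h(iy)|\le2(1-|y|/r)^{-d/2}\sup_{B(0,r)}|h| .
\end{equation}

Take $h_k(x,t)=v_k(x)e^{N_kt}$. Applying (\ref{sup}) to small balls, we get $N_k^{-1}\log|h_k|\le b\cdot x+t+o(1)$ locally uniformly in $\R^{n+1}$. The linear function $b\cdot x+t$ has gradient of length $\tau$. Use (\ref{poisson}) in the ball with centre $(x,0)$ and radius $|y|+\delta$. This gives (\ref{cupper}) with an additional term $\tau\delta$, and $\delta>0$ is arbitrary.

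To prove (\ref{L2}), fix a ball $B(a,r/2)$. For large $k$ it contains a point $x_k$ with $N_k^{-1}\log|v_k(x_k)|\ge b\cdot a-r$. For a real unit vector $e$ let $\varphi(z)=v_k(x_k+2rze)$. By (\ref{cupper}), for large $k$ and all $e$,
$$K(\varphi)\le CrN_k,\qquad \Big|N_k^{-1}\log\max_{\overline\D}|\varphi|-b\cdot a\Big|\le Cr,$$
where $C$ depends only on $n$ and $b$. Lemma \ref{bounds} c) and polar coordinates in $B(x_k,r)\supset B(a,r/2)$ yield
$$\limsup_{k\to\infty}\int_{B(a,r/2)}\big|N_k^{-1}\log|v_k|-b\cdot x\big|^2dx\le Cr^{n+2}.$$
A fixed compact set is covered by $O(r^{-n})$ such balls. Letting $r\to0$ proves (\ref{L2}).
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec:5}

For a nonzero solution $u$ of a linear second order elliptic equation with smooth coefficients, the set $\{u=0,\ \nabla u=0\}$ has dimension at most $n-2$ (see \cite{HS}). Thus the unit normal $\mathbf n$ is defined $\HH^{n-1}$-almost everywhere on $Z_u$. Together with Sard's theorem, this also shows that $u$ has only simple real zeros on almost every line of a given direction.

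Let $v_k$, $N_k$, $b$ and $\tau$ be as in section \ref{sec:4}. Fix $a\in\R^n$ and an orthonormal basis $e_1,\dots,e_n$, and put $X(x)=\prod_l\chi((x-a)\cdot e_l)$. We claim that
\begin{equation}\label{claim}
\liminf_{k\to\infty}A_k\ge\frac{n\theta_n}\pi,\qquad\text{where}\quad
A_k=\frac1{N_k}\int_{Z_{v_k}}X\sum_{l=1}^n|\mathbf n\cdot e_l|\,d\HH^{n-1}.
\end{equation}
After a rigid motion and multiplication of $v_k$ by a positive constant, we may assume that $a=0$ and that the basis is the standard one. We may also pass to a subsequence along which $A_k$ tends to its lower limit.

For $w\in e_l^\perp\cap[-\frac12,\frac12]^n$ set
$$
f_{k,l,w}(z)=e^{-N_kb\cdot w}v_k(w+ze_l),\qquad X_l(w)=\prod_{m\ne l}\chi(w_m),
$$
$$
D_{k,l}(w)=\int_{-1}^1\big|N_k^{-1}\log|f_{k,l,w}(t)|-b_lt\big|\,dt .
$$
By (\ref{L2}), $D_{k,l}\to0$ in $L^2(dw)$. Along a further subsequence, $D_{k,l}\to0$ almost everywhere and $D_{k,l}\le D_l$ for some $D_l\in L^2(dw)$. For almost every $w$ the functions $f_{k,l,w}$ then satisfy (\ref{upper}) and (\ref{mean}), with $b_l$ in place of $b$. The maximum of $\log|f_{k,l,w}|$ over $I$ is at least its mean, so $K(f_{k,l,w})\le CN_k(1+D_l(w))$. By (\ref{crude}),
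\begin{equation}\label{minorant}
J_\varepsilon(f_{k,l,w})\ge-CN_k^2(1+D_l(w))^2\qquad\text{for all }\varepsilon>0 .
\end{equation}

The equation for $v_k$ gives
$$\sum_{l=1}^n\re\int X\,\frac{\partial_l^2v_k}{v_k+i\varepsilon}\,dx=-N_k^2\int X\,\frac{v_k^2}{v_k^2+\varepsilon^2}\,dx\longrightarrow-N_k^2\qquad(\varepsilon\to0).$$
Integrate the $l$-th term first in $x_l$. Fatou's lemma applies because of (\ref{minorant}), and yields
\begin{equation}\label{sumJ}
\sum_{l=1}^n\int X_l(w)\,J(f_{k,l,w})\,dw\le-N_k^2 .
\end{equation}
On the other hand, the area formula for the projections of $Z_{v_k}$ onto the hyperplanes $e_l^\perp$ gives
\begin{equation}\label{sumnu}
\sum_{l=1}^n\int X_l(w)\,\nu(f_{k,l,w})\,dw=N_kA_k .
\end{equation}

Now apply Proposition \ref{key} on almost every line, with a fixed $s\in[0,\tau)$. Multiply by $X_l$, integrate in $w$ and sum over $l$. By (\ref{minorant}) we may use Fatou's lemma again, this time as $k\to\infty$. From (\ref{sumJ}) and (\ref{sumnu}) we obtain
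$$-1+2\pi(\tau-s)\liminf_{k\to\infty}A_k\ge|b|^2-ns^2 .$$
Choose $s=\theta_n\tau$. Since $1+|b|^2=\tau^2$ and $1-n\theta_n^2=2n\theta_n(1-\theta_n)$,
$$\liminf_{k\to\infty}A_k\ge\frac{\tau^2-ns^2}{2\pi(\tau-s)}=\frac{n\theta_n\tau}\pi .$$
As $\tau\ge1$, this proves (\ref{claim}).

Finally, integrate (\ref{claim}) over $a\in B(0,\rho)$ and average over all orthonormal bases. For fixed $x$, the integral of $X(x)$ in $a$ is at most $1$, and it vanishes if $|x|\ge\rho+\sqrt n$. The average of $\sum_l|\mathbf n\cdot e_l|$ is $nm_n$. Fatou's lemma and (\ref{dens}) give
$$\frac{n\theta_n}\pi\,|B(0,\rho)|\le nm_n\,\alpha_*\,|B(0,\rho+\sqrt n)| .$$
Letting $\rho\to\infty$, we conclude that $\alpha_*\ge\kappa_n$. \qed

\section{Proof of Theorem \ref{thm2}}\label{sec:6}

We use the following consequence of \cite[Theorem 1.2 and Proposition 6.1]{L}; see also Remark 7.2 there.

\begin{lemma}[Logunov]\label{logunov}
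Let $O$ be a point of a smooth Riemannian manifold of dimension $d\ge3$. There is $\rho_0>0$ such that for every $\Lambda>0$ there is $\Lambda'$ with the following property. If $h$ is harmonic in $B(q,8r)\subset B(O,\rho_0)$ and $\HH^{d-1}(Z_h\cap B(q,8r))\le\Lambda r^{d-1}$, then
$$\sup_{B(q,2r)}|h|\le\Lambda'\sup_{B(q,r)}|h| .$$
\end{lemma}

Indeed, if the frequency $\beta$ of $h$ in $B(q,4r)$ is large, the quoted proposition gives $N\ge\beta/10$ and at least $[\sqrt N]^{d-1}2^{c\log N/\log\log N}$ disjoint balls in $B(q,8r)$, of radius $4r/\sqrt N$ and centred at zeros of $h$. By the scaled form of the quoted theorem, each has nodal measure at least $c(r/\sqrt N)^{d-1}$. So $\beta$ is bounded in terms of $\Lambda$, and a bound on the frequency gives the doubling inequality.

Fix $R>2$ and a compact set $E\subset\Omega$, and put $\rho_j=R/\sqrt{\lambda_j}$. We claim that
\begin{equation}\label{local}
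\liminf_{j\to\infty}\ \inf_{p\in E}\ \lambda_j^{(n-1)/2}\,\HH^{n-1}\big(Z_{u_j}\cap B(p,\rho_j)\big)\ge\alpha(R)\,|B(0,R)| .
\end{equation}
Suppose not. Along a subsequence there are points $p_j\to p\in E$ at which the quantity in (\ref{local}) tends to a limit smaller than the right-hand side. Multiply the metric by $\lambda_j$ and use normal coordinates at $p_j$. We obtain metrics $g_j$ on $B_R=B(0,R)\subset\R^n$ that converge smoothly to the Euclidean metric, and solutions $w_j$ of $\Delta_{g_j}w_j+w_j=0$ with bounded nodal measure in $B_R$. By unique continuation we may normalize so that $\sup_{B_1}|w_j|=1$.

Apply Lemma \ref{logunov} on $M\times\R$, with $O=(p,0)$, to the harmonic functions $u_je^{\sqrt{\lambda_j}\,t}$. For each small $r>0$ we get a constant $C$, independent of large $j$, such that $\sup_{B(q,2r)}|w_j|\le C\sup_{B(q,r)}|w_j|$ for all $g_j$-balls with $B(q,8r)\subset B_R$. Hence
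$$\sup_{B_{\rho+r}}|w_j|\le C\sup_{B_\rho}|w_j|\qquad(1\le\rho\le R-7r).$$
Iterating, we see that the $w_j$ are locally uniformly bounded in $B_R$. By elliptic estimates a subsequence converges in $C^2_{\rm loc}(B_R)$ to a solution $w\not\equiv0$ of $\Delta w+w=0$.

Near a zero of $w$ at which $\nabla w\ne0$, the sets $Z_{w_j}$ are graphs that converge in $C^1$ to $Z_w$. The remaining zeros of $w$ form an $\HH^{n-1}$-null set. Therefore
$$\liminf_{j\to\infty}\HH^{n-1}_{g_j}(Z_{w_j}\cap B_R)\ge\HH^{n-1}(Z_w\cap B_R)\ge\alpha(R)|B_R| .$$
This contradiction proves (\ref{local}).

For large $j$ the balls $B(p,\rho_j)$ with $p\in E$ lie in a fixed compact subset of $\Omega$. Balls of radius $\rho_j$ centred in that subset have volume $(1+o(1))\lambda_j^{-n/2}|B_R|$, uniformly. By Fubini's theorem,
$$\int_E\HH^{n-1}\big(Z_{u_j}\cap B(p,\rho_j)\big)\,dp\le(1+o(1))\,\lambda_j^{-n/2}\,|B_R|\,\HH^{n-1}(Z_{u_j}\cap\Omega).$$
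With (\ref{local}) this gives $\liminf\lambda_j^{-1/2}\HH^{n-1}(Z_{u_j}\cap\Omega)\ge\alpha(R)\Vol(E)$. Let $R\to\infty$, apply Theorem \ref{thm1}, and let $E$ exhaust $\Omega$. \qed

\section{Proof of Theorem \ref{thm3}}\label{sec:7}

All three parts follow from one statement about stationary random functions. Lemmas \ref{wang} and \ref{logunov} are not needed here.

\begin{prop}\label{rice}
Let $0<q\le\tau^2$ with $\tau>0$. Let $f$ be a random entire function, real on $\R$, whose law is invariant under real translations. Suppose that
\begin{enumerate}[i)]
\item $|f(z)|\le Ae^{\tau|\im z|}$ for all $z$, where the random variables $\log A$ and $\log|f(0)|$ are square integrable;
\item $f''(0)$ is integrable and $\E\big(f''(0)\mid f(0)\big)=-qf(0)$.
\end{enumerate}
Then the expected number $\varrho$ of real zeros per unit length, counted with multiplicity, satisfies
$$\pi\varrho\ge\tau-\sqrt{\tau^2-q}>\frac q{2\tau}.$$
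\end{prop}

\begin{proof}
The second inequality is elementary, and for the first we may assume $\pi\varrho\le\tau$. Let $N_j=2^j$ and $f_j(z)=f(N_jz)$. Then $\E\nu(f_j)=N_j\varrho$ and
$$K(f_j)\le1+\tau N_j+\log A-\log|f(0)| .$$
By (\ref{crude}), the variables $J_\varepsilon(f_j)/N_j^2$ have a common integrable lower bound. Stationarity and ii) give
$$\E J_\varepsilon(f_j)=-qN_j^2\,\E\frac{f(0)^2}{f(0)^2+\varepsilon^2},$$
so $\E J(f_j)\le-qN_j^2$ by Fatou's lemma.

Condition (\ref{upper}) holds almost surely with $b=0$. So does (\ref{mean}), because the expectations of $N_j^{-1}\int_{-1}^1|\log|f_j||$ equal $2N_j^{-1}\E|\log|f(0)||$ and are summable. Proposition \ref{key} and Fatou's lemma give $-q+2\pi(\tau-s)\varrho\ge-s^2$ for $0\le s\le\tau$. With $s=\pi\varrho$ this reads $(\tau-\pi\varrho)^2\le\tau^2-q$.
\end{proof}

In each case below $\log|u|$ is square integrable, since $u$ is either a nonzero analytic function on a compact connected manifold or a nonzero polynomial in Gauss space. As in section \ref{sec:5}, the zeros of $u$ on the random curves that we use are almost surely simple, and their expected number is given by the area formula.

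\medskip
\noindent\emph{Proof of a).} Let $\gamma$ be the geodesic whose initial vector is distributed according to the normalized Liouville measure, and let $f=u\circ\gamma$. This function is stationary. Given $\gamma(0)$, the mean of $f''(0)$ is $\Delta u(\gamma(0))/n$, so ii) holds with $q=\lambda/n$. By Crofton's formula,
$$\varrho=m_n\,\HH^{n-1}(Z_u)/\Vol(M).$$

To check i), write $\gamma(t)=g\exp(tY)H$, where $Y$ is a unit vector of the Lie algebra of $G$ orthogonal to that of $H$. Complete $Y=Y_1$ to an orthonormal basis $Y_1,Y_2,\dots$, regarded as left-invariant vector fields. The lift $\tilde u$ of $u$ belongs to the finite-dimensional space $V\subset L^2(G)$ on which $-\sum Y_l^2=\lambda$. The $Y_l$ act on $V$ as skew-adjoint operators, and
$$\|Yv\|^2\le\sum_l\|Y_lv\|^2=\lambda\|v\|^2\qquad(v\in V).$$
Hence $f(z)=(e^{zY}\tilde u)(g)$ satisfies i) with $\tau=\sqrt\lambda$ and a constant $A$. Proposition \ref{rice} gives $\pi\varrho\ge\theta_n\sqrt\lambda$, which is a).

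\medskip
\noindent\emph{Proof of b).} Use the same random geodesic. Now $f$ is a trigonometric polynomial of degree at most $\ell$ with bounded coefficients, so we may take $\tau=\ell$ and $q=\ell(\ell+n-1)/n$. Then $\tau^2-q=\frac{n-1}n\ell(\ell-1)$. Almost every great circle meets an equator twice, so Crofton's formula becomes $\pi\varrho=\HH^{n-1}(Z_u)/\HH^{n-1}(S^{n-1})$. Proposition \ref{rice} gives b).

\medskip
\noindent\emph{Proof of c).} The polynomial $u$ has degree $\ell$. Let $\xi,\eta$ be independent standard Gaussian vectors in $\R^n$ and let $f(z)=u(\xi\cos z+\eta\sin z)$. This function is stationary, and i) holds with $\tau=\ell$ and $A=C(1+|\xi|+|\eta|)^\ell$. We have
$$f''(0)=\nabla^2u(\xi)(\eta,\eta)-\xi\cdot\nabla u(\xi),$$
and the mean of this over $\eta$ is $-\ell u(\xi)$. So ii) holds with $q=\ell$. The velocity $\eta$ is independent of the position $\xi$, and $\E|\eta\cdot\mathbf n|=\sqrt{2/\pi}$ for any unit vector $\mathbf n$. Hence
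$$\varrho=\sqrt{2/\pi}\,(2\pi)^{-n/2}\int_{Z_u}e^{-|x|^2/2}\,d\HH^{n-1}.$$
Thus $\pi\varrho$ is the left-hand side of c), and Proposition \ref{rice} completes the proof. \qed

\end{document}
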